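# Cohomological dimension of henselian valued fields

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $p$ be a prime. By a *henselian field of mixed characteristic* we mean a field $K$ of characteristic $0$ with a henselian valuation $v$, of any rank, whose residue field $k$ has characteristic $p$. We write $\mathcal O_K$ for the valuation ring and $\Gamma$ for the value group.

For a prime $\ell\ne p$, ramification theory gives $\operatorname{cd}_\ell K=\operatorname{cd}_\ell k+\dim_{\mathbb F_\ell}\Gamma/\ell\Gamma$. This paper solves the corresponding problem for $\ell=p$. Two extreme cases are known. If $v$ is discrete, Kato [7] proved that $\operatorname{cd}_pK=\dim_pk+1$, where $\dim_p$ is the $p$-dimension recalled in 1.2. If $K$ is perfectoid, its absolute Galois group is that of its tilt, and so $\operatorname{cd}_pK\le1$ (Scholze [13]). Gabber and Orgogozo [4] extended Kato's theorem to excellent henselian local domains, and Bouis [3] studied the syntomic cohomology of valuation rings over a perfectoid base. We know of no earlier formula for a general valuation.

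The obstacle is that $k$ and $\Gamma$ do not contain the answer. For every $n$ there is a field with $k$ algebraically closed, $\Gamma=\mathbb Q$ and $\operatorname{cd}_pK=n$ (see 4.3). We therefore replace $k$ by a larger field. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. The nilradical of the ultrapower $(\mathcal O_K/p)^{\mathbb N}/\mathcal U$ is a prime ideal. We denote the residue field at this prime by $K^\natural$.

Let $\Delta_0$ be the smallest convex subgroup of $\Gamma$ containing $v(p)$, and let $\Delta_1$ be the largest one not containing it. Put $\Gamma_0=\Gamma/\Delta_0$. Put $\varepsilon=1$ if $\Delta_0/\Delta_1$ is cyclic, and $\varepsilon=0$ otherwise.

**Theorem 1.** *For every henselian field $K$ of mixed characteristic,*
$$\operatorname{cd}_pK=\dim_pK^\natural+\dim_{\mathbb F_p}(\Gamma_0/p\Gamma_0)+\varepsilon .$$
*In particular $\operatorname{cd}_pK=\dim_pK^\natural$ if $v$ has rank one and is not discrete.*

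The following consequence does not mention the ultrafilter.

**Corollary.** *Assume that $v$ has rank one and is not discrete. Let $\rho$ be the supremum of the integers $r$ such that for every $\theta<1$ there exist $t_1,\dots,t_r\in\mathcal O_K$ with*
$$\Bigl|\sum_{0\le i_1,\dots,i_r<p}t_1^{i_1}\cdots t_r^{i_r}\,x_i^p\Bigr|\ge\theta\max_i|x_i|^p\qquad\text{for all }x_i\in K .$$
*Then $\rho\le\operatorname{cd}_pK\le\rho+1$.*

The invariance of cohomological dimension under tilting holds without any perfectoid hypothesis.

**Theorem 2.** *Let $K$ be a henselian field of mixed characteristic, and let $F$ be a complete valued field of characteristic $p$. Assume that both valuations have rank one and are not discrete. If $\mathcal O_K/a\simeq\mathcal O_F/b$ as rings for some non-zero non-units $a$ and $b$, then $\operatorname{cd}_pK=\dim_pF$.*

Over a general field, the cohomological dimension and the period of a central simple algebra do not bound its index (Merkurjev [11]). Over our fields they do.

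**Theorem 3.** *Let $K$ be a henselian field of mixed characteristic, and let $c=\operatorname{cd}_pK$.*

1. *If $c<\infty$, then $\operatorname{ind}A$ divides $(\operatorname{per}A)^{2c}$ for every central simple $K$-algebra $A$ of $p$-power period. If $c=\infty$, the algebras of period $p$ over $K(\mu_p)$ have unbounded index.*
2. *Assume that $K$ is complete of rank one and that $c<\infty$. Let $F$ be the function field of a curve over $K$. Then $\operatorname{ind}A$ divides $(\operatorname{per}A)^{2c+2}$ for every central simple $F$-algebra $A$ of $p$-power period.*

For discrete valuations, bounds of this kind are due to Parimala and Suresh [12].

The sections are arranged as follows.

Section 1 exhibits $K^\natural$, in the non-discrete rank one case, as the residue field of a spherically complete extension $L$ of $K$. The device of coarsening the valuation of an ultrapower is taken from Anscombe and Kuhlmann [1] and from Jahnke and Kartas [6]. The latter treat perfectoid fields, for which $K^\natural$ is perfect.

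In section 2 we compute $\operatorname{cd}_pL$. The manipulation of symbols follows the discrete case ([7], [2, §§4–5], [8, Lemmas 8, 12 and 16]). Since the filtration by principal units is now indexed by real numbers, induction on graded pieces is not available. We use spherical completeness instead.

Section 3 is needed to return from $L$ to $K$. A sequence of vanishing symbols has no evident reason to vanish in an ultrapower. We use norm varieties to obtain the required uniformity.

Sections 4 and 5 contain the proofs of the theorems.

### Table of contents

1. The field $K^\natural$.
2. Milnor $K$-groups of spherically complete fields.
3. Uniform vanishing of symbols.
4. Proofs of Theorems 1 and 2.
5. Proof of Theorem 3.

### Notation

All dimensions lie in $\mathbb N\cup\{\infty\}$. Valuations of rank one are written as absolute values. "Almost all $n$" refers to $\mathcal U$. For a field $F$ put $h_q(F)=K_q^M(F)/p$. We call $F$ *$p$-special* if the degree of every finite extension of $F$ is a power of $p$.

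We use the following theorems.

**(A)** If $\operatorname{char}F=0$, then $h_q(F)\simeq H^q(F,\mu_p^{\otimes q})$ (Rost and Voevodsky [16]). Hence $\operatorname{cd}_pF\le n$ if and only if $h_{n+1}(F')=0$ for all finite extensions $F'/F$. If $F$ is $p$-special, it suffices to take $F'=F$.

**(B)** If $\operatorname{char}F=0$, $\mu_p\subset F$, and $F'=F(b^{1/p})$ has degree $p$, then the sequence
$$h_q(F')\xrightarrow{\ N\ }h_q(F)\xrightarrow{\ \{b\}\cdot\ }h_{q+1}(F)$$
is exact ([15, §5] together with [16]; see also [9]).

**(C)** Let $F\supset\mu_p$ have characteristic $0$, and let $\alpha\in h_m(F)$ be a non-zero symbol. There is a smooth projective integral $F$-scheme $X$ such that $\alpha$ vanishes over $F(X)$, and such that $X_{F'}$ has a closed point of degree prime to $p$ for every field $F'\supset F$ over which $\alpha$ vanishes. (This is due to Rost; see [14, Theorem 1.21]. For $m=1$ take the Kummer extension.)

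**(D)** If $\operatorname{char}F=p$, then $\operatorname{dlog}\colon h_q(F)\to\Omega^q_F$ is injective (Bloch, Gabber and Kato [2, Theorem 2.1]).

## 1. The field $K^\natural$

### 1.1. Ultraproducts

Let $K$ be a henselian field of characteristic $0$ or $p$ with a non-discrete valuation of rank one and residue characteristic $p$. Let $(K_n)$ be a sequence of finite extensions of $K$, and let $M=\prod K_n/\mathcal U$. For $x=(x_n)\in M$ put $|x|=\lim_{\mathcal U}|x_n|\in[0,\infty]$. The rings
$$V=\{x\in M:|x|\le1\},\qquad B=\{x\in M:|x|<\infty\}$$
contain the henselian valuation ring $\prod\mathcal O_{K_n}/\mathcal U$, so they are henselian valuation rings. The residue field $L$ of $B$ inherits an absolute value, and its residue field is that of $V$. If $K_n=K$ for all $n$, we write $L=K_{\mathcal U}$.

**Lemma 1.**

1. *The field $L$ is spherically complete, and $|L^*|=\mathbb R_{>0}$.*
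2. *Let $a\in K$ with $0<|a|<1$. The residue field of $K_{\mathcal U}$ is the fraction field of $\bigl((\mathcal O_K/a)^{\mathbb N}/\mathcal U\bigr)_{\rm red}$.*
3. *Assume $\operatorname{char}K=0$. Every finitely generated $K$-subalgebra of $K_{\mathcal U}$ has a $K$-homomorphism to $K$. The map $h_q(K)\to h_q(K_{\mathcal U})$ is injective.*

*Proof.* (1) The second assertion holds because $|K^*|$ is dense. For the first it suffices to treat a nested sequence of closed balls with centres $a_j=(a_{j,n})_n$ and strictly decreasing radii $\gamma_j$. Let $j(n)$ be the largest $j\le n$ such that $|a_{i+1,n}-a_{i+2,n}|<\gamma_i$ for all $i\le j-2$. Then $j(n)\to\infty$ along $\mathcal U$. The element $(a_{j(n),n})_n$ is at distance at most $\gamma_i$ from $a_{i+1}$ for every $i$, so it lies in every ball.

(2) An element $(x_n)$ of the ultrapower of $\mathcal O_K/a$ is nilpotent if and only if $\lim_{\mathcal U}|x_n|<1$. Moreover, every unit of $V$ or its inverse is represented by a sequence in $\mathcal O_K$.

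(3) The ring $B$ is henselian with residue characteristic $0$. Hence a maximal subfield of $B$ containing $K$ maps isomorphically onto $K_{\mathcal U}$, and $K_{\mathcal U}$ embeds in $M$ over $K$. A finite system of equations over $K$ with a solution in $M$ has a solution in $K$. This proves the first assertion.

An equality in $h_q(K_{\mathcal U})$ follows from finitely many defining relations. To obtain the second assertion, apply the first to the algebra generated by the entries of these relations and their inverses. ∎

By (2), the residue field of $K_{\mathcal U}$ is $K^\natural$. We use the notation $K^\natural$ for this field in characteristic $p$ as well.

### 1.2. The $p$-dimension

Let $k$ be a field of characteristic $p$, and define $r(k)$ by $[k:k^p]=p^{r(k)}$. This number is unchanged by finite extensions. Let $H_p^{q+1}(k)$ be the cokernel of
$$\wp\colon\Omega_k^q\to\Omega_k^q/d\Omega_k^{q-1},\qquad a\operatorname{dlog}\{b_1,\dots,b_q\}\mapsto(a^p-a)\operatorname{dlog}\{b_1,\dots,b_q\}.$$

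**Definition 1** (cf. [7], [4]). The $p$-dimension $\dim_pk$ is the least $n$ such that $r(k)\le n$ and $H_p^{n+1}(k')=0$ for all finite extensions $k'/k$.

Thus $r(k)\le\dim_pk\le r(k)+1$.

**Definition 2.** Let $t_1,\dots,t_r$ be elements of a field, and let $I=\{0,\dots,p-1\}^r$. For $i\in I$ put $t^i=t_1^{i_1}\cdots t_r^{i_r}$. For $x=(x_i)_{i\in I}$ put
$$S(x)=\sum_{i\in I}t^ix_i^p,\qquad f(x)=S(x)-x_0 .$$

Suppose that $t_1,\dots,t_r$ is a $p$-basis of $k$. The form $\operatorname{dlog}\{t_1,\dots,t_r\}$ identifies $\Omega_k^r$ with $k$, and $d\Omega_k^{r-1}$ with $\sum_{i\ne0}t^ik^p$. Therefore
$$H_p^{r+1}(k)=k/f(k^I).\tag{1}$$
By (1), the condition $\dim_pk\le n$ is expressed by a set of first order sentences, one for each degree $[k':k]$. So a field and its ultrapowers have the same $p$-dimension.

**Lemma 2.** *Let $k\subset l$ be fields of characteristic $p$. Assume that there is a $k$-linear map $R\colon l\to k$ with $R(1)=1$ and $R(x^p)=R(x)^p$. Then $\dim_pk\le\dim_pl$.*

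*Proof.* Let $t_1,\dots,t_r\in k$ be $p$-independent. A non-trivial relation $S(x)=0$ over $l$ can be scaled so that some $x_i=1$, and $R$ turns it into a non-trivial relation over $k$. Hence no such relation exists. It follows that $l/k$ is separable and $r(k)\le r(l)$.

Let $n=\dim_pl<\infty$. The only case needing proof is $r(k)=r(l)=n$. Let $k'/k$ be finite, and define $f$ by a $p$-basis of $k'$. The ring $l'=k'\otimes_kl$ is a product of finite extensions of $l$, each separable over $k'$. The chosen elements form a $p$-basis of each factor, so $f\colon l'^I\to l'$ is surjective by (1). The retraction $1\otimes R\colon l'\to k'$ is $k'$-linear and commutes with $p$th powers, so it commutes with $f$. Hence $f(k'^I)=k'$. ∎

## 2. Milnor $K$-groups of spherically complete fields

In this section $L$ is a spherically complete field with $|L^*|=\mathbb R_{>0}$. It has valuation ring $\mathcal O$, maximal ideal $\mathfrak m$ and residue field $k$ of characteristic $p$. Every finite extension of $L$ is a field of the same kind. Our aim is the following.

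**Proposition 1.** *If $\operatorname{char}L=0$, then $\operatorname{cd}_pL=\dim_pk$.*

When $r=r(k)$ is finite, we fix $t_1,\dots,t_r\in\mathcal O^*$ lifting a $p$-basis of $k$, and we use them to define $S$ and $f$. We give $L^I$ the maximum norm.

### 2.1. An additive lemma

Here $L$ may have characteristic $0$ or $p$.

**Lemma 3.** *Assume $r<\infty$.*

1. *For every $y\in\mathcal O$ there is $x\in\mathcal O^I$ with $|y-S(x)|\le|p|$.*
2. *Let $C\ge1$ and $|p|C\le1$. For every $y\in L$ with $|y|\le C$ there is $x\in L^I$ with $|x|^p\le C$ and $|y-f(x)|\le1$.*

*Proof.* In case (1) put $g=S$, $C=1$ and $e=|p|$. In case (2) put $g=f$ and $e=1$. On the ball $D=\{x:|x|^p\le C\}$ we have
$$|g(x+z)-g(x)-g(z)|\le|p|C\le e .$$
Put $\delta(x)=|y-g(x)|\le C$, and suppose that $\delta(x)>e$ for all $x\in D$.

Let $D(x)\subset D$ be the closed ball with centre $x$ and radius $\delta(x)^{1/p}$. If $|z|^p\le\delta(x)$, then $|S(z)|\le\delta(x)$ and $|g(z)-S(z)|<\delta(x)$. Consequently $x'\in D(x)$ implies $\delta(x')\le\delta(x)$ and $D(x')\subset D(x)$. By spherical completeness and Zorn's lemma, some ball $D(x)$ is minimal among these balls.

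Choose $w\in L$ with $|w|^p=\delta(x)$, and expand the residue of $(y-g(x))/w^p$ in the $p$-basis. This gives $z$ with $|z|^p\le\delta(x)$ and $|y-g(x)-S(z)|<\delta(x)$. Then $\delta(x+z)<\delta(x)$, so $D(x+z)$ is strictly contained in $D(x)$. This is a contradiction. ∎

### 2.2. Generators

From now on $\operatorname{char}L=0$. We have $L^*=\mathcal O^*L^{*p}$, and $uw^p\mapsto\bar u$ defines a homomorphism $h_1(L)\to h_1(k)$.

This homomorphism respects the Steinberg relation for $x$ and $1-x$. That is clear if both are units. If one of them lies in $\mathfrak m$, the other has trivial image. If $|x|>1$, then $1-x$ and $-x$ have the same image. We obtain surjections
$$\operatorname{sp}\colon h_q(L)\to h_q(k).$$

For $q\ge1$ and $0<\gamma<1$, let $U_q(\gamma)\subset h_q(L)$ be generated by the symbols $\{u,y_2,\dots,y_q\}$ with $|u-1|\le\gamma$. The kernel of $\operatorname{sp}$ is $\bigcup_\gamma U_q(\gamma)$, because lifting the entries of symbols gives an inverse of $\operatorname{sp}$ modulo this subgroup. By Hensel's lemma, $U_q(\gamma)=0$ for small $\gamma$.

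**Proposition 2.** *Assume $r<\infty$ and $q\ge1$. Every element of the kernel of $\operatorname{sp}$ on $h_q(L)$ has the form*
$$\sum_{j_2<\dots<j_q}\{u_{j_2\dots j_q},t_{j_2},\dots,t_{j_q}\},\qquad u_{j_2\dots j_q}\in1+\mathfrak m .$$

*Proof.* Let $T_q(\gamma)$ be the group of such sums with all $|u_{j_2\dots j_q}-1|\le\gamma$. We show that $U_q(\gamma)=T_q(\gamma)$. This is trivial for $q=1$.

Let $q=2$. For non-zero $x,z\in\mathfrak m$ put $w=1-xz$. The elements $(1-x)/w$ and $x(1-z)/w$ have sum $1$. Their Steinberg relation gives
$$\{1-x,1-z\}\in\{w,L^*\}\subset U_2(|xz|).\tag{2}$$

Next let $0<|x|\le\gamma$. For non-zero $y\in\mathcal O$ we have $\{1-xy,y\}=-\{1-xy,x\}$. If $y=\sum y_i$ with non-zero $y_i\in\mathcal O$, then $1-xy\equiv\prod(1-xy_i)$ modulo $x^2\mathcal O$. Hence
$$\{1-xy,y\}\equiv\sum_i\{1-xy_i,y_i\}\pmod{U_2(\gamma^2)}.\tag{3}$$

Consider a generator $\{1-x,y\}$ of $U_2(\gamma)$. We may assume that $y$ is a unit. By Lemma 3 (1) and formula (2), we may replace $y$ by a unit $S(b)$ with $b\in\mathcal O^I$, at the cost of an element of $U_2(|p|\gamma)$. Apply (3) with $x/y$ in place of $x$, and with the non-zero terms $y_i=t^ib_i^p$. Each symbol on the right lies in $T_2(\gamma)$. Thus
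$$U_2(\gamma)\subset T_2(\gamma)+U_2\bigl(\gamma\max(\gamma,|p|)\bigr).$$
After finitely many repetitions the last term is zero.

Let $q>2$. Applying the case $q=2$ repeatedly, we see that $U_q(\gamma)$ is generated by the symbols $\{u,t_{j_2},\dots,t_{j_q}\}$ with $|u-1|\le\gamma$ and arbitrary indices. If an index is repeated, the symbol is a multiple of $\{u,-1\}$. It is then zero for odd $p$, and it lies in $U_q(|2|\gamma)$ for $p=2$, by (2) with $z=2$. So $U_q(\gamma)\subset T_q(\gamma)+U_q(|p|\gamma)$, and we conclude in the same way. ∎

### 2.3. The top degree

Assume that $r<\infty$ and that $L$ contains a primitive $p$th root of unity $\zeta$. Put $\lambda=\zeta-1$. Then $|\lambda|^{p-1}=|p|$, and
$$(1+\lambda X)^p=1+\lambda^p\bigl(X^p-X+\lambda G(X)\bigr),\qquad G\in\mathcal O[X],\ \deg G<p .\tag{4}$$
In particular $1+\lambda^p\mathfrak m\subset L^{*p}$. Put $\tau=\{-t_1,\dots,-t_r\}$.

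**Proposition 3.** *The homomorphism $\psi\colon k\to h_{r+1}(L)$ given by $\bar a\mapsto\{1+\lambda^pa\}\cdot\tau$ induces an isomorphism $H_p^{r+1}(k)\simeq h_{r+1}(L)$.*

*Proof.* **Step 1.** We first produce relations. For $i\ne0$, the element $\tau$ is a multiple of $\{-t^i\}$ in the ring $h_*(L)$. For odd $p$ this holds because symbols are alternating and $-1$ is a $p$th power. For $p=2$ it follows from the identity $\{-a,-b\}=\{-ab,-b\}$.

For $x\in\mathfrak m^I$ put
$$n(x)=(1+x_0)^p\prod_{i\ne0}(1+t^ix_i^p).$$
Since $\{1+t^ix_i^p,-t^i\}=0$, we get $\{n(x)\}\cdot\tau=0$.

Fix $C>1$ with $|\lambda|C^2<1$. By (4),
$$n(\lambda x)\equiv1+\lambda^pf(x)\pmod{\lambda^p\mathfrak m}\qquad\text{if }|x|^p\le C.\tag{5}$$
Thus $\psi$ kills $f(k^I)$, and it factors through $H_p^{r+1}(k)$ by (1).

**Step 2.** We prove surjectivity. By (D), $h_{r+1}(k)=0$. Proposition 2, applied to $-t_1,\dots,-t_r$, shows that every element of $h_{r+1}(L)$ is $\{u\}\cdot\tau$ with $u\in1+\mathfrak m$.

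Suppose that $\gamma=|u-1|>|\lambda|^p$. After scaling by a $p$th power, Lemma 3 (1) gives $x$ with $|x|^p\le\gamma$ and $|u-1-S(x)|\le|p|\gamma$. Then
$$|u/n(x)-1|\le\max(\gamma^2,\ |p|\gamma^{1/p}).$$
The right side is a continuous function of $\gamma$, and it is smaller than $\gamma$ on the interval $(|\lambda|^p,1)$. After finitely many replacements of $u$ by $u/n(x)$, we therefore have $u=1+\lambda^py$ with $|y|\le C$. By Lemma 3 (2) and formula (5), one more replacement gives $u\in1+\lambda^p\mathcal O$.

**Step 3.** We prove injectivity. Let $\psi(\bar a)=0$. We must show that $\bar a\in f(k^I)$, so we may assume that $X^p-X-\bar a$ is irreducible. By (4), the field $L'=L((1+\lambda^pa)^{1/p})$ is unramified of degree $p$. Its residue field is $k'=k(\alpha)$, where $\alpha^p-\alpha=\bar a$.

By (B), $\tau$ is the norm of some $z\in h_r(L')$. In $h_r(L')$ we then have $\tau=\sum_\sigma\sigma z$, where $\sigma$ runs over $\operatorname{Gal}(L'/L)$. Write
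$$\operatorname{dlog}\operatorname{sp}(z)=c\operatorname{dlog}\{\bar t_1,\dots,\bar t_r\},\qquad c\in k'.$$
It follows that $\operatorname{Tr}_{k'/k}c=1$. Since $\wp$ kills logarithmic forms, $w=c^p-c$ lies in $\sum_{i\ne0}\bar t^{\,i}k'^p$. Hence
$$\bar ac=(\alpha c)^p-\alpha c-\alpha^pw\in f(k'^I).$$
The trace commutes with $f$, so $\bar a\in f(k^I)$. ∎

*Proof of Proposition 1.* The map $\operatorname{dlog}\circ\operatorname{sp}$ shows that $h_q(L)\ne0$ for $q\le r(k)$. This settles the case $r(k)=\infty$.

Let $r=r(k)<\infty$. By (D) and Proposition 2, $h_{r+2}(L')=0$ for every finite extension $L'/L$. So both $\operatorname{cd}_pL$ and $\dim_pk$ lie in $\{r,r+1\}$. Adjoining $\zeta$ is injective on $h_{r+1}$. Hence, by (A) and Proposition 3, $\operatorname{cd}_pL=r$ if and only if $H_p^{r+1}$ vanishes for the residue field of every finite extension of $L(\zeta)$.

Every finite extension $k'$ of $k$ is the residue field of some finite extension $L'$ of $L$. The residue field $k''$ of $L'(\zeta)$ has degree less than $p$ over $k'$. By (1) and the trace, $H_p^{r+1}(k')\to H_p^{r+1}(k'')$ is injective. So the last condition is equivalent to $\dim_pk=r$. ∎

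## 3. Uniform vanishing of symbols

**Lemma 4.** *Let $m\ge1$. There are a dense open subset $W$ of the split torus of dimension $m$ over $\mathbb Q(\mu_p)$ and a smooth projective morphism $\mathcal X\to W$ with the following property. For every $p$-special field $F\supset\mathbb Q(\mu_p)$ and every $a=(a_1,\dots,a_m)\in W(F)$,*
$$\{a_1,\dots,a_m\}=0\text{ in }h_m(F)\iff\mathcal X_a(F)\ne\emptyset .$$

*Proof.* Apply (C) to the symbol $\{T_1,\dots,T_m\}$ over $\mathbb Q(\mu_p)(T_1,\dots,T_m)$. Spread the resulting scheme $X$ out to a smooth projective morphism $\mathcal X\to W$ with $\mathcal X$ integral.

The symbol vanishes in the function field of $\mathcal X$, and the $T_j$ are units on $\mathcal X$. Specializing along a regular system of parameters shows that it vanishes in every residue field of $\mathcal X$. This proves the implication from right to left.

Conversely, let $\{a_1,\dots,a_m\}=0$. Put $F'=F((s_1))\cdots((s_m))$ and $T_j=a_j(1+s_j)$. This defines a point of $W$ over the rank $m$ valuation ring of $F'$. Its generic point maps to the generic point of $W$, and its reduction is $a$. The $1+s_j$ are $p$th powers, so $\{T_1,\dots,T_m\}=0$ over $F'$.

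By (C), $X$ has a point over an extension of $F'$ of degree prime to $p$. The residue degree of this extension is also prime to $p$, so its residue field is $F$. By properness the point reduces to a point of $\mathcal X_a(F)$. ∎

**Proposition 4.** *Let $E$ be a $p$-special henselian field of mixed characteristic with a non-discrete valuation of rank one. Then $\operatorname{cd}_pE_{\mathcal U}\le\operatorname{cd}_pE$.*

*Proof.* We use the notation $M$ and $B$ of 1.1 for the constant sequence $E$. Note that $\mu_p\subset E$.

A monic irreducible polynomial over $E_{\mathcal U}$ lifts to a monic polynomial over $B$, which is irreducible over $M$. Almost all of its components are then irreducible over $E$, so its degree is a power of $p$. Hence $E_{\mathcal U}$ is $p$-special. By (A), it suffices to show that $h_m(E)=0$ implies $h_m(E_{\mathcal U})=0$.

Take a symbol with entries $a=(a_1,\dots,a_m)$ in $E_{\mathcal U}$. After multiplying the entries by suitable $p$th powers we have $a\in W(E_{\mathcal U})$. Lift $a$ to $\tilde a\in W(B)$, and represent $\tilde a$ by a sequence of points of $W(E)$. By Lemma 4, each of these points lifts to $\mathcal X(E)$. So $\tilde a$ lifts to $\mathcal X(M)$, and by properness to $\mathcal X(B)$. Thus $\mathcal X_a(E_{\mathcal U})\ne\emptyset$, and the symbol vanishes by Lemma 4. ∎

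## 4. Proofs of Theorems 1 and 2

### 4.1. Mixed characteristic

*Proof of Theorem 1.* **Step 1.** Assume that $v$ has rank one and is not discrete. For a finite extension $K'/K$, the field $K'_{\mathcal U}$ is finite over $K_{\mathcal U}$. By Lemma 1 (3), $h_q(K')$ embeds in $h_q(K'_{\mathcal U})$. So (A) and Proposition 1 give
$$\operatorname{cd}_pK\le\operatorname{cd}_pK_{\mathcal U}=\dim_pK^\natural .$$

For the opposite inequality, let $E$ be the fixed field of a Sylow pro-$p$ subgroup of the absolute Galois group of $K$. It is $p$-special, and $\operatorname{cd}_pE=\operatorname{cd}_pK$. Define a $K$-linear map $R\colon E\to K$ by
$$R(x)=[K':K]^{-1}\operatorname{Tr}_{K'/K}(x),$$
where $K'$ is any finite subextension of $E/K$ containing $x$. The degree $[K':K]$ is prime to $p$, and the conjugates of $x$ all have the same absolute value. Hence
$$R(1)=1,\qquad|R(x)|\le|x|,\qquad|R(x^p)-R(x)^p|\le|p|\,|x|^p .$$
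Applied term by term to sequences, $R$ induces a map $E^\natural\to K^\natural$ as in Lemma 2. That lemma and Propositions 1 and 4 give
$$\dim_pK^\natural\le\dim_pE^\natural=\operatorname{cd}_pE_{\mathcal U}\le\operatorname{cd}_pE=\operatorname{cd}_pK .$$

**Step 2.** Assume that $v$ is discrete of rank one. Then $K^\natural$ is the ultrapower of $k$, so $\dim_pK^\natural=\dim_pk$ by 1.2. The assertion is Kato's formula $\operatorname{cd}_pK=\dim_pk+1$ from [7].

**Step 3.** In general, $\mathcal O_K[1/p]$ is a henselian valuation ring with value group $\Gamma_0$. Its residue field $K_1$ has characteristic $0$. The field $K_1$ carries a henselian valuation of rank one, with value group $\Delta_0/\Delta_1$ and residue characteristic $p$. The image of $\mathcal O_K$ in $K_1$ is a valuation ring contained in $\mathcal O_{K_1}$ and containing its maximal ideal. The argument of Lemma 1 (2) therefore shows that $K^\natural=K_1^\natural$.

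Let $K'/K$ be finite, and let $K_1'$ and $\Gamma_0'$ be the corresponding residue field and value group. Since the residue characteristic is $0$, there is an isomorphism of groups
$$h_q(K')\simeq\bigoplus_jh_{q-j}(K_1')\otimes\textstyle\bigwedge^j(\Gamma_0'/p\Gamma_0')$$
(see [17]). The spaces $\Gamma_0'/p\Gamma_0'$ and $\Gamma_0/p\Gamma_0$ have the same dimension, and every finite extension of $K_1$ occurs as some $K_1'$. By (A),
$$\operatorname{cd}_pK=\operatorname{cd}_pK_1+\dim_{\mathbb F_p}\Gamma_0/p\Gamma_0 .\tag{6}$$
Apply Step 1 or Step 2 to $K_1$. ∎

*Proof of the Corollary.* It suffices to show that $\rho=r(K^\natural)$. Tuples satisfying the stated inequality with $\theta=1-1/n$ define $p$-independent elements of $K^\natural$.

Conversely, take $r$ such elements of $K^\natural$. After inverting some of them, we may represent them by sequences in $\mathcal O_K$. Suppose that for some $\theta<1$ the inequality fails for almost all $n$. Choose vectors $x$ violating it, scaled so that $|x|=1$. They give a non-trivial relation $S(x)=0$ over $K^\natural$, which is impossible. ∎

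### 4.2. Characteristic $p$

**Lemma 5.** *In the situation of 1.1, assume that the fields $K_n$ are complete of characteristic $p$. Let $k$ be the residue field of $V$. Then $r(M)=r(k)$. If this number $r$ is finite, then $H_p^{r+1}(M)\simeq H_p^{r+1}(k)$.*

*Proof.* Let $t_1,\dots,t_r\in V$ have $p$-independent residues. If $x\in M^I$ is non-zero and $x_j$ is a coordinate of least valuation with respect to $V$, then
$$S(x)\in x_j^pV^* .\tag{7}$$
So $t_1,\dots,t_r$ are $p$-independent in $M$, and $r(M)\ge r(k)$. We may now assume that their residues form a $p$-basis of $k$. Let $S_n$ and $f_n$ be the components of $S$ and $f$.

We claim that for almost all $n$, every $y\in K_n$ admits $x\in K_n^I$ with
$$|x|^p\le2|y|,\qquad|y-S_n(x)|\le|y|/2 .$$
Otherwise choose counterexamples $y_n$, and scale them by $p$th powers so that $|y_n|\to1$. This contradicts Lemma 3 (1) for $L$, in which $|p|=0$.

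By successive approximation and completeness we obtain $y=S_n(x)$ with $|x|^p\le2|y|$. Thus $t_1,\dots,t_r$ is a $p$-basis of $M$.

In this representation $y-f_n(x)=x_0$ has absolute value at most $(2|y|)^{1/p}$. Repeating the step, we find that $y$ is congruent modulo $f_n(K_n^I)$ to an element of absolute value at most $3$. Lemma 3 (2) with $C=3$ now gives $M=f(M^I)+V$.

By (7), $f(x)\in V$ implies $x\in V^I$. By Hensel's lemma, $f(V^I)$ contains the maximal ideal of $V$. Hence $M/f(M^I)\simeq k/f(k^I)$, and we apply (1). ∎

*Proof of Theorem 2.* Let $M$ be the ultrapower of $F$. Each finite extension of $M$ is an ultraproduct of finite extensions of $F$, so Lemma 5 applies to it. The residue fields which arise are exactly the finite extensions of $F^\natural$. Therefore
$$\dim_pF=\dim_pM=\dim_pF^\natural .$$
By Lemma 1 (2) we have $F^\natural\simeq K^\natural$. Apply Theorem 1. ∎

### 4.3. An example

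Fix $n\ge1$ and elements $c_j\in\mathbb C_p$ with $|p|<|c_j|<1$. Let $K_j$ be the strict henselization of $\mathbb C_p(T_{1,j},\dots,T_{n,j})$ for the Gauss norm. Embed $K_j$ in $K_{j+1}$ by
$$T_{i,j}=T_{i,j+1}^p+c_jT_{i,j+1},$$
and put $K=\bigcup_jK_j$. The residue field of $K$ is algebraically closed, and its value group is $\mathbb Q$. Neither depends on the $c_j$. Nevertheless
$$\operatorname{cd}_pK=n\ \text{ if }\prod_j|c_j|>0,\qquad\qquad\operatorname{cd}_pK\le1\ \text{ if }\prod_j|c_j|=0 .$$

To see this, let $\partial_{i,j}$ be the extension of $\partial/\partial T_{i,j}$ to $K$. It has norm $1$ on $K_j$. For $l\ge j$, the derivation $\partial_{i,l}$ is $\partial_{i,j}$ times an element of absolute value $|c_j\cdots c_{l-1}|$.

In the first case, $\partial_{i,j}$ has norm at most $\prod_{l\ge j}|c_l|^{-1}$ on $K$, and this bound tends to $1$. So the sequences $(\partial_{i,j})_j$ induce derivations of $K^\natural$ dual to the elements $(T_{i,j})_j$. Hence $r(K^\natural)\ge n$, and Theorem 1 gives $\operatorname{cd}_pK\ge n$. Equality holds because $K$ has transcendence degree $n$ over $\mathbb C_p$.

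In the second case, let $x\in\mathcal O_{K_j}$. For large $l$, all the $\partial_{i,l}x$ are divisible by $p$. The ring $\mathcal O_{K_l}/p$ is ind-étale over a polynomial ring over $\mathcal O_{\mathbb C_p}/p$, and every element of $\mathcal O_{\mathbb C_p}/p$ is a $p$th power. So $x$ is a $p$th power modulo $p$. Thus $K^\natural$ is perfect, and $\operatorname{cd}_pK\le1$.

## 5. Proof of Theorem 3

The splitting fields in the next proposition are of the kind used in [12] for discrete valuations.

**Proposition 5.** *Let $K$ be a henselian field of mixed characteristic with a non-discrete valuation of rank one. Assume that $r=r(K^\natural)$ is finite, and let $q\ge2$. Then any finitely many elements of $h_q(K)$ vanish over a common extension of degree at most $p^{2r}$.*

*Proof.* Let $L=K_{\mathcal U}$, and let $t_1,\dots,t_r$ lift a $p$-basis of its residue field $k$. The field $L_1=L(t_1^{1/p},\dots,t_r^{1/p})$ has residue field $k^{1/p}$. Hence $h_q(L)$ maps into the kernel of $\operatorname{sp}$ on $h_q(L_1)$. Apply Proposition 2 to $L_1$ and the elements $t_j^{1/p}$. Since $q\ge2$, this kernel vanishes over the field
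$$L_2=L[Z_1,\dots,Z_r]/(Z_1^{p^2}-t_1,\dots,Z_r^{p^2}-t_r).$$

The vanishing of finitely many elements of $h_q(K)$ over $L_2$ follows from finitely many relations. Their entries are units of $A[Z_1,\dots,Z_r]/(Z_j^{p^2}-t_j)_j$ for some finitely generated $K$-subalgebra $A\subset L$ containing the $t_j$. Apply a homomorphism $A\to K$ given by Lemma 1 (3). Any residue field of the resulting algebra of rank $p^{2r}$ has the required property. ∎

*Proof of Theorem 3 (1).* Passing to $K(\mu_p)$ changes neither $c$ nor the period and index of an algebra of $p$-power period. So assume that $\mu_p\subset K$, and identify $\operatorname{Br}(K)[p]$ with $h_2(K)$. Put $d=\dim\Gamma_0/p\Gamma_0$, and let $K_1$ be as in 4.1.

Let $c<\infty$. Choose $y_1,\dots,y_d\in K^*$ whose values form a basis of $\Gamma_0/p\Gamma_0$. Every element of $h_2(K)$ has the form $\beta+\sum_j\{b_j,y_j\}$, where $\beta$ is a sum of symbols in units of $\mathcal O_K[1/p]$.

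The reduction of $\beta$ in $h_2(K_1)$ has a splitting field of degree at most $p^{2\operatorname{cd}_pK_1}$. If the valuation of $K_1$ is not discrete, this follows from Proposition 5 and Theorem 1. If it is discrete, with residue field $\kappa$, then [12] bounds the index by $p^{\max(1,2r(\kappa))}$, while $\operatorname{cd}_pK_1\ge r(\kappa)+1$.

The corresponding unramified extension of $K$ kills $\beta$, and adjoining the $y_j^{1/p}$ kills the remaining terms. By (6), the index is at most $p^{2c}$, and hence divides $p^{2c}$.

For an algebra $A$ of period $p^m$, split $p^{m-1}[A]$ by an extension of degree dividing $p^{2c}$. This extension is henselian of mixed characteristic and has $\operatorname{cd}_p\le c$. We conclude by induction on $m$.

Now let $c=\infty$. By Theorem 1, either $d$ or $r(K^\natural)$ is infinite. For elements $y_1,\dots,y_{2m}$ of a field containing $\mu_p$, let $D(y)$ be the tensor product of the symbol algebras $(y_{2j-1},y_{2j})$ of degree $p$. Let $Y_j$ be its standard generators, so that $Y_j^p=y_j$. It suffices to find, for every $m$, a tuple $y$ over $K$ such that $D(y)$ is a division algebra.

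If $d=\infty$, take $y_j$ whose values are independent in $\Gamma_0/p\Gamma_0$. The basis monomials in the $Y_j$ then have values in distinct cosets of $\Gamma_0$. Comparison of leading terms shows that $D(y)$ has no zero divisors.

If $r(K^\natural)=\infty$, let $V$ be the localization of $\mathcal O_K^{\mathbb N}/\mathcal U$ at the radical of $p$. It is a valuation ring of the ultrapower of $K$, with residue field $K^\natural$. Take $y_j\in V$ with $p$-independent residues. The $V$-order generated by the $Y_j$ reduces to the field $K^\natural(\bar y_1^{1/p},\dots,\bar y_{2m}^{1/p})$, so $D(y)$ has no zero divisors. Almost all of its components are therefore division algebras over $K$. ∎

*Proof of Theorem 3 (2).* We reduce to completions, as in Harbater, Hartmann and Krashen [5]. Let $\Sigma$ be the set of rank one valuations of $F$ which either extend the valuation of $K$ or are trivial on $K$. We use the following theorem of Mehmeti [10]. Let $G$ be a connected rational linear algebraic group over $F$. Assume that $G$ acts on a smooth $F$-variety $X$, and that $X(F')$ is empty or a single $G(F')$-orbit for every field $F'\supset F$. If $X$ has a point over the completion $F_w$ for every $w\in\Sigma$, then $X(F)\ne\emptyset$.

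Put $e=\gcd\bigl(\deg A,(\operatorname{per}A)^{2c+2}\bigr)$. Take $G=\mathrm{GL}_1(A)$, and let $X$ be the variety of right ideals of $A$ of reduced dimension $e$. It has a point over a field exactly when the index of $A$ over that field divides $e$.

Each $F_w$ is a henselian field of mixed characteristic. (If $w$ is trivial on $K$, compose it with the valuation of its residue field, which is finite over $K$.) The absolute Galois group of $F_w$ is a closed subgroup of that of $F$, so
$$\operatorname{cd}_pF_w\le\operatorname{cd}_pF\le c+1 .$$
By part (1), $X(F_w)\ne\emptyset$ for every $w\in\Sigma$. Hence $X(F)\ne\emptyset$. ∎
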